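\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Torus}{\mathbb T}
\newcommand{\Disc}{\mathbb D}
\newcommand{\eps}{\varepsilon}
\newcommand{\del}{\partial}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\cE}{\mathcal E}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cU}{\mathcal U}
\newcommand{\cT}{\mathcal T}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\hy}{\hat y}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Ext}{Ext}

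\begin{document}

\title[Thin vortex tubes for 3D Euler]{On Thin Vortex Tubes and their Spines for 3D Euler}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Abstract}

We consider vortex tubes of radius $\eps$ and fixed circulation for the three-dimensional incompressible Euler equations. Around every smooth embedded closed curve, and for every $\tau_0>0$, we construct finite energy solutions with Lipschitz velocity whose vorticity stays in such a tube for $0\le t\le\tau_0\eps$. In this time the core turns on the order of $1/\eps$ times, and the tube travels on the order of $|\log\eps|$ times its own radius.

We prove that the spine of the tube obeys the local induction law, in the sharp form given by the Biot--Savart integral cut off at arc length $e^{1/4}\eps/2$, with an error $O(\eps|\log\eps|^C)$. No symmetry, analyticity or a priori concentration of the vorticity is assumed.

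\section{Introduction}

In this paper we construct thin vortex tubes of arbitrary shape for the incompressible Euler equations in $\R^3$,
\begin{equation}\label{euler}
\left\{\begin{aligned}
&\del_t\omega+u\cdot\nabla\omega=\omega\cdot\nabla u,\\
&u=\curl(-\Delta)^{-1}\omega,
\end{aligned}\right.
\end{equation}
and we determine how they move. By a thin tube we mean a solution whose vorticity fills a solid torus of radius $\eps\ll1$ around a closed curve $\gamma$. We take the circulation to be $2\pi$ and the vorticity to be nearly uniform across the core, and we write $\ell=\log(1/\eps)$.

Formal asymptotics going back to Kelvin and Da Rios \cite{DR} predict that the tube keeps its circular section and moves with the normal part of the velocity
\begin{equation}\label{cutoff}
\frac12\int_{|s_*-s|>\frac12e^{1/4}\eps}\frac{\gamma'(s_*)\times(\gamma(s)-\gamma(s_*))}{|\gamma(s)-\gamma(s_*)|^3}\dd s_*
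=\frac\ell2\,\gamma'\times\gamma''+O(1),
\end{equation}
where $s$ is arc length. See \cite{Crow,MS,CT} and \cite[Chapter 11]{Saffman}. The leading term is the local induction law, or binormal flow. The difficulty in proving this is that the core spins with angular velocity $\eps^{-2}$. The local theory for such data \cite{GSR,CS} works on the turnover time scale $\eps^2$, during which the predicted displacement is a vanishing fraction of the radius.

Almost-sharp fronts for the surface quasi-geostrophic (SQG) equation were introduced in \cite{CFR} as a planar model of this problem, following the analogy between SQG and 3D Euler in \cite{CMT}. Their spine was found in \cite{FLR}, their limit equations in \cite{FR12}, and analytic examples were constructed in \cite{FR15}. Khor and Rodrigo \cite{KR} obtained the approximate equation and the evolution of the spine for more singular versions of SQG, for fronts that are assumed to exist. Here we return to the three-dimensional problem. We keep the plan of \cite{KR}, which consists of tubular coordinates, the asymptotics of a parameterised integral, an average across the transition region, and a spine. To this we add a proof that the tube exists.

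For \eqref{euler}, the known constructions of tubes obeying the local induction law rely on a symmetry. They include rings \cite{Fraenkel,BCM,GJZ} and helices \cite{DDMW}. The knotted tubes of \cite{EP} lie in steady Beltrami fields, whose vorticity is not concentrated in the tubes. For general curves, Jerrard and Seis \cite{JS} derived the binormal flow under the hypothesis that the vorticity remains concentrated. For the Navier--Stokes equations, general filaments are treated for short times in \cite{BGH}, and their binormal motion in \cite{FV} when the circulation is small compared with the viscosity; see also \cite{FIV}. The Gross--Pitaevskii analogue is treated in \cite{DJMW}, where the constructive problem for Euler is recorded as open.

Our main results are Theorems \ref{thm-existence} and \ref{thm-spine}. Given any smooth embedded closed curve $\gamma$ and any $\tau_0>0$, we find solutions of \eqref{euler} on $[0,\tau_0\eps]$ with the following properties.
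\begin{enumerate}
\item The vorticity is supported in a tube which is circular, of radius $\eps$, up to an error $O(\eps^2\ell^C)$. Inside, it equals $2\eps^{-2}(\gamma'+O(\eps\ell))$.
\item The normal velocity of the spine of the tube is that given by \eqref{cutoff}, up to an error $O(\eps\ell^C)$.
\item Both statements survive perturbations of the initial tube of size $\eps^n$ in a Sobolev norm, for some fixed $n$.
\end{enumerate}
Thus the tube is followed for $\tau_0/(2\pi\eps)$ revolutions, and a point of curvature $\kappa$ advances by about $\tau_0\kappa\ell/2$ radii. To our knowledge, this is the first proof that a thin Euler vortex tube of general shape stays coherent for long enough to move by more than its own thickness.

We do not prove the vortex filament conjecture of \cite{JS,DDMW}. That conjecture concerns times of order $1/\ell$, over which the shape of $\gamma$ changes by order one, and our times are much shorter. Remark \ref{rem-limits} describes two obstacles to going much further.

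The proof combines an approximate solution of arbitrary order with a linear estimate that loses only a fixed power of $\eps$, a scheme familiar from \cite{Grenier}. For general vortex columns, the bounds of \cite{GS} give subexponential growth, which is too weak for $1/\eps$ revolutions. We use a property of the uniform core. When a straight tube is perturbed by displacing its vortex lines, the linearised flow conserves the $L^2$ norm of the velocity perturbation. This norm is Arnold's second variation of the energy \cite{AK}, computed in the frame where the core is at rest. Our key estimate (Proposition \ref{prop-energy}) shows that on a curved tube it grows at a rate of at most $C\eps\ell$ per revolution.

Section \ref{sec-notation} fixes notation, and Section \ref{sec-evolution} writes \eqref{euler} as an equation for the tube. In Section \ref{sec-thin} we derive an approximate equation for a thin tube, and in Section \ref{sec-approx} we correct its solution to arbitrary order. Section \ref{sec-stability} contains the stability estimates. The main theorems are stated and proved in Section \ref{sec-spine}. The asymptotics of the Biot--Savart integral are left to the Appendix.

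\section{Notation}\label{sec-notation}

Let $\Torus=\R/\mathbb Z$, let $\Disc\subset\R^2=\mathbb C$ be the closed unit disc, and put $M=\Torus\times\Disc$. For $y=re^{i\theta}\in\Disc$ we write $q=r^2$ and $\del_\theta=y_1\del_2-y_2\del_1$, and $\langle f\rangle$ is the mean of $f$ in $\theta$. As in \cite{KR}, a subscript $*$ indicates evaluation at the variables of integration.

The curve $\gamma:\Torus\to\R^3$ is smooth, embedded and of unit speed. Other lengths are obtained by scaling. We put $T=\gamma'$ and $k=\gamma''$, fix a smooth, periodic, positively oriented orthonormal frame $(T,N_1,N_2)$, and let $\sigma=N_1'\cdot N_2$. A vector at $\gamma(s)$ is split as $v=v_\parallel T+v_\perp$. We identify $a_1N_1+a_2N_2$ with $a_1+ia_2$, so that $T\times{}$ is multiplication by $i$. Dots and crosses always denote the products of $\R^3$. Finally,
\begin{equation}\label{defG}
\begin{gathered}
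G(s)=\lim_{\rho\to0}\Big[\frac12\int_{|s_*-s|>\rho}\frac{T_*\times(\gamma-\gamma_*)}{|\gamma-\gamma_*|^3}\dd s_*+\frac12\log\frac{2\rho}e\;T\times k\Big],\\
V=G+\tfrac12\big(\ell+\tfrac34\big)T\times k .
\end{gathered}
\end{equation}
The integrand is $T\times k/(2|s_*-s|)+O(1)$, so $V$ differs from the integral in \eqref{cutoff} by $O(\eps)$.

\section{Evolution equation for a vortex tube}\label{sec-evolution}

\begin{defn}
A vortex tube is an orientation preserving $C^1$ embedding $X:M\to\R^3$. Its vorticity $\omega[X]$ vanishes outside $X(M)$ and is given inside by
\[
\omega[X]\circ X=\frac{2\,\del_sX}{\det\nabla X}.
\]
Its velocity is
\[
u[X](x)=\frac1{2\pi}\int_M\frac{\del_sX_*\times(x-X_*)}{|x-X_*|^3}\dd s_*\dd y_* .
\]
\end{defn}

The field $\omega[X]$ is bounded, divergence free and has flux $2\pi$. Its vortex lines are the curves $X(\cdot,y)$. The field $u[X]=\curl(-\Delta)^{-1}\omega[X]$ is continuous and belongs to $L^2(\R^3)$.

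\begin{prop}[Evolution of a vortex tube]\label{prop-evolution}
If a $C^1$ family of vortex tubes satisfies
\begin{equation}\label{tube}
\del_tX=U[X]:=u[X]\circ X,
\end{equation}
then $\omega[X(t)]$ solves \eqref{euler} in the sense of distributions.
\end{prop}

\begin{proof}
For a test field $\phi$ we have $\int\omega\cdot\phi=2\int_M\phi(X)\cdot\del_sX$. Integrating by parts in $s$,
\begin{equation}\label{variation}
\frac{\mathrm d}{\mathrm dt}\int\omega\cdot\phi=2\int_M(\curl\phi)(X)\cdot(\del_tX\times\del_sX).
\end{equation}
By \eqref{tube} this equals $\int\curl\phi\cdot(u\times\omega)$.
\end{proof}

The same definitions apply when $s$ has any other period. If
\begin{equation}\label{scaling}
X(s,y,t)=\eps Y(s/\eps,y,t/\eps^2),
\end{equation}
then $X$ solves \eqref{tube} on $M$ exactly when $Y$ solves it on $M_\eps=(\R/\eps^{-1}\mathbb Z)\times\Disc$.

\section{Thin vortex tubes}\label{sec-thin}

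\subsection{Tubular neighbourhood coordinates}

We look for tubes of the form
\begin{equation}\label{ansatz}
X(s,y,t)=\gamma(s)+\eps Z\big(s,e^{it/\eps^2}y,\tau\big),\qquad\tau=t/\eps .
\end{equation}
Rotating the labels $y$ does not change the vorticity. So \eqref{tube} becomes $\cE(Z)=0$, where
\[
\cE(Z)=\eps\del_\tau Z+\del_\theta Z-\cU[Z],\qquad\cU[Z]=\eps U[\gamma+\eps Z].
\]
The rescaled Jacobian is $\cJ(Z)=\det(T+\eps\del_sZ,\del_1Z,\del_2Z)$. Since $\dv u=0$, every $Z$ satisfies
\begin{equation}\label{liouville}
\begin{aligned}
(\eps\del_\tau+\del_\theta)\cJ={}&\det(\eps\del_s\cE,\del_1Z,\del_2Z)+\det(T+\eps\del_sZ,\del_1\cE,\del_2Z)\\
&+\det(T+\eps\del_sZ,\del_1Z,\del_2\cE).
\end{aligned}
\end{equation}

Suppose that each map $Z_\perp(s,\cdot)$ embeds $\Disc$ in the plane. Corollary \ref{cor-slender} then gives $\cU[Z]=\mathcal A+\eps\ell\mathcal B$, with $\mathcal A$ and $\mathcal B$ smooth up to $\eps=0$. In this section we treat $\ell$ as a constant, and $O(\eps^j)$ refers to Taylor expansion in $\eps$. The Taylor coefficients of $\mathcal A$ and $\mathcal B$ are uniquely determined by $\cU$, so \eqref{liouville} still holds coefficient by coefficient. We write
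\[
\cU[Z]=U_0[Z]+\eps U_1[Z]+O(\eps^2).
\]
By Corollary \ref{cor-slender}, $U_0[Z]$ is the planar velocity, evaluated at $Z_\perp$, of the vorticity obtained by pushing $2\dd y$ forward by $Z_\perp(s,\cdot)$.

\begin{defn}
A core state is a triple $p=(c,\zeta,\vartheta)$, where $c(s)$ is a smooth normal field and $\zeta,\vartheta$ are smooth real functions of $(s,q)\in\Torus\times[0,1]$. We set
\[
Z^0(p)=c+\zeta T+\hy,\qquad\hy=e^{i\vartheta}y .
\]
\end{defn}

Here $c$ displaces the core, $\zeta$ slides its layers along the axis, and $\vartheta$ twists them. The map $y\mapsto\hy$ preserves area and commutes with rotations. We use $\hy$ as the coordinate on $\Disc$, and in Sections \ref{sec-thin} and \ref{sec-approx} the symbols $\nabla$ and $\dv$ refer to it. We have $U_0[Z^0]=i\hy=\del_\theta Z^0$, so each $Z^0(p)$ solves the equation at leading order.

\subsection{The linearised planar problem}

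Let $L\xi=\del_\theta\xi-DU_0[Z^0(p)]\xi$. The variations of $Z^0$ are $DZ^0(p)p'=c'+\zeta'T+i\vartheta'\hy$. For a smooth field $R$ on $M$, define the core state
\[
\Pi R=\Big(\frac1\pi\int_\Disc R_\perp,\ \langle R_\parallel\rangle,\ \frac{\langle R_\perp\cdot i\hy\rangle}{r^2}\Big).
\]
Then $\Pi DZ^0(p)p'=p'$.

\begin{lem}\label{lem-planar}
\begin{enumerate}
\item If $\dv R_\perp=0$, then $R=L\xi+DZ^0(p)\Pi R$ for a smooth field $\xi$ with $\dv\xi_\perp=0$. It can be chosen linear in $R$ and smooth in any parameters.
\item For every normal field $\eta$,
\[
\Pi L\eta=\Big(0,\ 0,\ \frac1q\int_0^q\langle\dv\eta\rangle_*\dd q_*\Big).
\]
\end{enumerate}
\end{lem}

\begin{proof}
(1) We may assume $\Pi R=0$. Since $(L\xi)_\parallel=\del_\theta\xi_\parallel$, the axial equation is solved by integrating in $\theta$.

For the normal part take $\xi_\perp=i\nabla\psi$, and let $\psi_j$ be the Fourier coefficients of $\psi$ on $r=1$. This displacement changes the planar vorticity by a sheet of strength $-2\del_\theta\psi$ on $r=1$. Inside the disc, the sheet has stream function
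\[
H\psi=\sum_ji\sgn(j)\,\psi_j\,r^{|j|}e^{ij\theta}.
\]
Hence $DU_0\xi=i\xi_\perp+i\nabla H\psi$. Also $\del_\theta\xi_\perp=i\xi_\perp+i\nabla\del_\theta\psi$, and so
\[
(L\xi)_\perp=i\nabla(\del_\theta\psi-H\psi).
\]
Write $R_\perp=i\nabla f$. The condition $\Pi R=0$ allows us to take $\langle f\rangle=0$, and it gives $f_{\pm1}=0$. Put $\psi_j=f_j/(i(j-\sgn j))$ for $|j|\ge2$, and $\psi_j=0$ otherwise. This determines $H\psi$. Now let $\psi$ be the primitive in $\theta$ of $f+H\psi$ with mean zero. Its boundary coefficients are the chosen $\psi_j$, so it solves the equation.

(2) The kernel of $U_0$ is odd, so $\int_\Disc U_0[Z]=0$ for all $Z$. This gives the first component, and the second is clear. By Stokes' theorem, $\langle U_0[Z]\cdot\del_\theta Z_\perp\rangle=r^2$ for all $Z$ near $Z^0$. Linearising,
\[
\langle DU_0\eta\cdot i\hy\rangle=-\langle\del_\theta\eta\cdot i\hy\rangle=-\langle\eta\cdot\hy\rangle .
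\]
So the third component is $2\langle\eta\cdot\hy\rangle/r^2$, and the divergence theorem gives the formula.
\end{proof}

\subsection{An approximate equation for a thin tube}

Define the system $\del_\tau p=F(p)$ by
\begin{equation}\label{slow}
\left\{\begin{aligned}
\del_\tau c&=V_\perp,\\
\del_\tau\zeta&=G_\parallel+\int_q^1(\sigma+\del_s\vartheta_*)\dd q_*,\\
\del_\tau\vartheta&=\frac1q\int_0^q\del_s\zeta_*\dd q_*-k\cdot c .
\end{aligned}\right.
\end{equation}
The last two equations describe long axisymmetric Kelvin waves in the core. Related formal equations appear in \cite{MS,CT}.

\begin{thm}[Approximate equation]\label{thm-approx}
To each core state $p$ one can associate a smooth field $Z^1(p)$, affine in $(c,\ell)$ and smooth in any parameters, with the following property. For every smooth path $p(\tau)$, the map $Z=Z^0(p)+\eps Z^1(p)$ satisfies
\[
\cE(Z)=\eps DZ^0(p)\big[\del_\tau p-F(p)\big]+O(\eps^2),\qquad\cJ(Z)=1+O(\eps^2).
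\]
\end{thm}

\begin{proof}
We have
\[
(\del_sZ^0)_\parallel=\del_s\zeta-k\cdot(c+\hy),\qquad(\del_sZ^0)_\perp=(\del_sc)_\perp+\zeta k+i(\sigma+\del_s\vartheta)\hy .
\]
For a normal field $\eta$,
\[
\cJ(Z^0+\eps\eta)=1+\eps\big[(\del_sZ^0)_\parallel-\nabla\zeta\cdot(\del_sZ^0)_\perp+\dv\eta\big]+O(\eps^2).
\]
Choose $\eta$ to make the bracket vanish, by taking the gradient of the solution of a Dirichlet problem in $\Disc$. Since $\nabla\zeta$ is radial, $\langle\dv\eta\rangle=k\cdot c-\del_s\zeta$.

Put $R=L\eta-U_1[Z^0]$. For $p$ independent of $\tau$ we have $\cE(Z^0+\eps\eta)=\eps R+O(\eps^2)$, and the coefficient of $\eps$ in \eqref{liouville} gives $\dv R_\perp=0$. Let $\xi$ be given by Lemma \ref{lem-planar}(1), and set $Z^1=\eta-\xi$. Then, for any path $p(\tau)$,
\[
\cE(Z)=\eps DZ^0(p)[\del_\tau p+\Pi R]+O(\eps^2),\qquad\cJ(Z)=1+O(\eps^2).
\]
It remains to show that $\Pi R=-F(p)$. By Lemma \ref{lem-planar}(2), $-\Pi L\eta$ is the right-hand side of the third equation in \eqref{slow}. We compute $\Pi U_1[Z^0]$ from \eqref{U1}, where now
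\[
\Delta_\perp=\hy-\hy_*,\qquad\Delta_\parallel=\zeta-\zeta_*,\qquad\mathsf e=(\del_sc)_\perp+\zeta_*k+i\mu_*\hy_*,\qquad\mu=\sigma+\del_s\vartheta .
\]
In particular $U_1[Z^0]$, $\eta$ and $Z^1$ are affine in $(c,\ell)$. The constant $G$ contributes $(G_\perp,G_\parallel,0)$.

Consider next the terms that are linear in $k$ or in $(\del_sc)_\perp$. They are equivariant under a simultaneous rotation of that vector and of $\hy$. Their axial and azimuthal components therefore have frequencies $\pm1$ in $\theta$, and they contribute only to the first component of $\Pi$. That component is a mean over $\Disc\times\Disc$. The mean of $-\log|\Delta_\perp|$ is $\frac14$, and the mean of $(k\cdot\Delta_\perp)\Delta_\perp/|\Delta_\perp|^2$ is $\frac12k$. The terms with denominator $\overline{\Delta_\perp}^{\,2}$ have numerators depending only on $r$ and $r_*$, so their mean is zero. The total is $\frac i2(\ell+\frac14)k+\frac i4k=\frac12(\ell+\frac34)T\times k$.

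There remain the terms containing $i\mu_*\hy_*$. Their normal and axial parts are
\[
\frac1\pi\int_\Disc\mu_*(\zeta-\zeta_*)\,\overline{\Big(\frac{\hy_*}{(\hy-\hy_*)^2}\Big)}\dd\hy_*
\quad\text{and}\quad
-\frac1\pi\int_\Disc\mu_*\operatorname{Re}\frac{\hy_*}{\hy-\hy_*}\dd\hy_* .
\]
On a circle $|\hy_*|=r_*\ne r$, the mean of $\hy_*/(\hy-\hy_*)^2$ is zero. The mean of $\hy_*/(\hy-\hy_*)$ is $0$ if $r_*<r$ and $-1$ if $r_*>r$. So the normal part vanishes, and the axial part is $\int_q^1\mu_*\dd q_*$. Adding these contributions gives \eqref{slow}.
\end{proof}

\section{Approximate solutions of arbitrary order}\label{sec-approx}

The map $F$ is affine. Its linear part $F'$ does not depend on $\ell$.

\begin{lem}\label{lem-slow}
For every smooth source $f$ on $[0,\tau_0]$, the equation $\del_\tau p=F'p+f$ with $p(0)=0$ has a unique smooth solution.
\end{lem}

\begin{proof}
The component $c$ is found by integration, so we may include $k\cdot c$ in the source. For each Fourier mode in $s$, the remaining system is an ODE with a bounded operator on $H^j(0,1)^2$, for every $j$. It therefore suffices to bound all derivatives a priori. Without sources,
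\[
\frac12\frac{\mathrm d}{\mathrm d\tau}\iint(\zeta^2+q\vartheta^2)\dd q\dd s=\int_\Torus\iint_{q<q_*}\del_s\big(\zeta(q)\vartheta(q_*)\big)\dd q\dd q_*\dd s=0 .
\]
The system commutes with $\del_s$, so all $s$-derivatives of $\zeta$ are bounded in $L^2$. Up to sources,
\[
\del_\tau\del_q^j\vartheta=\int_0^1\lambda^j(\del_s\del_q^j\zeta)(\lambda q)\dd\lambda,\qquad\del_\tau\del_q^{j+1}\zeta=-\del_s\del_q^j\vartheta .
\]
By Minkowski's inequality, the integral is bounded in $L^2$ by $2\|\del_s\del_q^j\zeta\|_{L^2}$. Induction on $j$ now bounds every derivative.
\end{proof}

Let $p_0=(c_0,\zeta_0,\vartheta_0)$ be the solution of \eqref{slow} with zero initial data. Then $c_0=\tau V_\perp$. Since $k\cdot c_0=\tau k\cdot G$, the functions $\zeta_0$ and $\vartheta_0$ do not depend on $\ell$.

We now restore $\ell=\log(1/\eps)$. Call a family \emph{regular} if it is a smooth function of $(s,y,\tau)$ and of finitely many monomials $\eps^j\ell^{j'}$ with $j\ge1$. By Taylor's theorem, such a family has an asymptotic expansion $\sum\eps^jf_j$ whose coefficients are polynomials in $\ell$. We write $f=\cO(\eps^n)$ if $f_j=0$ for $j<n$. In that case every derivative of $f$ is $O(\eps^n\ell^C)$ for some $C$.

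\begin{prop}\label{prop-approx}
Let $\tau_0>0$ and $N\ge2$. There are $p=p_0+\cO(\eps)$ and $W$, both polynomials in $\eps$ and $\ell$ with smooth coefficients, such that $p|_{\tau=0}=0$ and
\begin{equation}\label{Zapp}
Z=Z^0(p)+\eps Z^1(p)+\eps^2W
\end{equation}
satisfies $\cE(Z)=\cO(\eps^{N+1})$ on $M\times[0,\tau_0]$.
\end{prop}

\begin{proof}
For any $Z$ of this form, $\gamma+\eps c_0$ and $Z-c_0$ are regular. Corollary \ref{cor-slender} with base curve $\gamma+\eps c_0$ shows that $\cU[Z]$ is regular, and hence so are $\cE(Z)$ and $\cJ(Z)$. By the uniqueness of the Taylor coefficients of $\mathcal A$ and $\mathcal B$, their expansions can be computed with $\ell$ treated as a constant. Theorem \ref{thm-approx} then gives
\begin{equation}\label{structure}
\cE(Z)=\eps DZ^0(p)[\del_\tau p-F(p)]+\eps^2\tilde\cE,\qquad\cJ(Z)=1+\eps^2\tilde\cJ,
\end{equation}
where $\tilde\cE$ and $\tilde\cJ$ depend smoothly on $\eps$ and on any parameters in $p$ and $W$.

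We arrange $\cE=\cO(\eps^n)$ and $\cJ-1=\cO(\eps^n)$ by induction. For $n=2$, take $p=p_0$ and $W=0$. Suppose that both hold for some $n\ge2$. Below, $\hy$, $L$ and $\Pi$ are those of $p_0$.

First add $\eps^n\eta$ to $Z$, where $\eta$ is normal and $-\dv\eta$ is the coefficient of $\eps^n$ in $\cJ$. Then $\cJ-1=\cO(\eps^{n+1})$, while $\cE=\eps^nR+\cO(\eps^{n+1})$ for some $R$. The coefficient of $\eps^n$ in \eqref{liouville} gives $\dv R_\perp=0$. So $R=L\xi+DZ^0(p_0)\Pi R$ by Lemma \ref{lem-planar}.

Next subtract $\eps^n\xi$ from $Z$. This removes $L\xi$ from $R$. Since $\dv\xi_\perp=0$, it changes $\cJ$ only by $\cO(\eps^{n+1})$.

Finally, add $\eps^{n-1}p'$ to $p$, where $\del_\tau p'-F'p'=-\Pi R$ and $p'(0)=0$. By \eqref{structure}, and because $\del_\tau p_0=F(p_0)$, this changes $\cE$ by $-\eps^nDZ^0(p_0)\Pi R+\cO(\eps^{n+1})$ and $\cJ$ by $\cO(\eps^{n+1})$. Each correction is obtained by applying a linear operation independent of $\ell$ to a polynomial in $\ell$, so the form \eqref{Zapp} is preserved.
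\end{proof}

\section{Stability of thin vortex tubes}\label{sec-stability}

Fix $\tau_0>0$ and an integer $m\ge3$, and let $Z$ be given by Proposition \ref{prop-approx}. We use the variables \eqref{scaling}, with $z=s/\eps$, so that the core has radius one and $0\le t\le\tau_0/\eps$. The approximate solution is
\[
\bar Y(z,y,t)=\eps^{-1}\gamma(\eps z)+Z(\eps z,e^{it}y,\eps t).
\]
It satisfies $\del_t\bar Y=U[\bar Y]+\mathsf r$, where $\|\mathsf r\|_{C^{m+1}}\le\eps^N$ for small $\eps$. We write $\Omega=\bar Y(M_\eps)$, $\bar\omega=\omega[\bar Y]$ and $\bar u=u[\bar Y]$.

\emph{Constants in this section depend only on $\gamma$, $\tau_0$ and $m$. Only the smallness required of $\eps$ depends on $N$.}

Let $\Gamma=\eps^{-1}\gamma+c$, where $c$ is the first component of $p$. This curve has curvature $O(\eps)$ and a tubular neighbourhood of radius $R_\eps\simeq1/\eps$. Its unit tangent is $T+O(\eps\ell)$. Since $Z^1(p)$ and $\del_\tau p$ are $O(\ell)$, we have in every $C^j(M_\eps)$
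\begin{equation}\label{geometry}
\bar Y=\Gamma+\zeta T+\hy+O(\eps\ell),\qquad\del_t\bar Y=i\hy+O(\eps\ell),
\end{equation}
where now $\hy=e^{i(t+\vartheta)}y$. So $\bar Y$ is an embedding, $\nabla\bar Y$ and its inverse have uniformly bounded derivatives, and $\Omega$ is close to the tube of radius one around $\Gamma$. The domains $\Omega$ are therefore covered by charts of unit size with uniform bounds. In particular they have extension operators $\Ext$ to $\R^3$ which are uniformly bounded on $C^1$ and on $H^m$.

\subsection{The velocity of a nearby tube}

Let $\mathbb P$ be the Leray projection on $L^2(\R^3)$. For a vector field $a$ on $M_\eps$, let $\xi$ be the field on $\Omega$ with $\xi\circ\bar Y=\nabla\bar Y\,a$. Define
\begin{equation}\label{defT}
\eta=(\xi\times\bar\omega)\mathbf 1_\Omega,\qquad v=\mathbb P\eta,\qquad\cT a=(\nabla\bar Y)^{-1}\,v\circ\bar Y .
\end{equation}
The operator $\cT=\cT[\bar Y]$ is uniformly bounded on $L^2(M_\eps)$. Regarded as a one-form, $\eta$ pulls back under $\bar Y$ to $-\iota_a\beta$, where $\beta=2\dd y_1\wedge\mathrm dy_2$ does not depend on time.

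\begin{lem}\label{lem-analytic}
There is $c_1>0$ such that $U$ is analytic from the ball of radius $c_1$ about $\bar Y(t)$ in $H^m(M_\eps)$ to $H^m(M_\eps)$. On this ball, $U$ and its first two differentials are bounded by $C/\eps$, and $u[Y]$ is Lipschitz on $\R^3$. Moreover,
\begin{equation}\label{DU}
DU[\bar Y](\nabla\bar Y\,a)=\nabla\bar Y\,\cT a+a\cdot\nabla\big(U[\bar Y]\big).
\end{equation}
\end{lem}

\begin{proof}
Write $Y=\Phi\circ\bar Y$ with $\Phi=\mathrm{id}+\Ext((Y-\bar Y)\circ\bar Y^{-1})$. This is a diffeomorphism of $\R^3$ if $c_1$ is small. The field $u=u[Y]\in\dot H^1$ is characterised by $\int\nabla u:\nabla\phi=\int\omega[Y]\cdot\curl\phi$. Also $\det\nabla\Phi\;\omega[Y]\circ\Phi=\nabla\Phi\,\bar\omega$. Changing variables, $\tilde u=u\circ\Phi$ satisfies
\begin{equation}\label{fixedpoint}
\nabla\tilde u=Q\big(\Xi+\nabla\tilde u\,(I-\mathsf A)\big),\qquad\mathsf A=\det\nabla\Phi\;\nabla\Phi^{-1}\nabla\Phi^{-T}.
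\end{equation}
Here $Q=I-\mathbb P$ acts on rows, and $\Xi$ is linear in $\bar\omega$ and rational in $\nabla\Phi$.

Let $\mathcal H=H^{m-1}(\Omega)\oplus H^{m-1}(\R^3\setminus\Omega)$. The projection $Q$ is bounded on $\mathcal H$, by the regularity theory for transmission problems \cite[Chapter 4]{McLean}. Indeed, in each unit chart one takes tangential difference quotients in $\Delta h=\dv f$ and recovers normal derivatives from the equation. Summing over charts and using $\|Q\|_{L^2\to L^2}\le1$ gives a bound independent of $\eps$.

Since $m\ge3$, the space $\mathcal H$ is an algebra contained in $L^\infty$. So a Neumann series solves \eqref{fixedpoint}, also for complex $Y-\bar Y$ in a slightly larger ball. It gives a holomorphic map with
\[
\|\nabla\tilde u\|_{\mathcal H}\lesssim\|\Xi\|_{\mathcal H}\lesssim|\Omega|^{1/2}\lesssim\eps^{-1/2}.
\]
In addition $\|\tilde u\|_{L^2(\Omega)}\le|\Omega|^{1/3}\|\tilde u\|_{L^6}\lesssim\eps^{-5/6}$. Since $U[Y]=\tilde u\circ\bar Y$, the bounds follow from Cauchy's estimates.

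By \eqref{variation}, the first variation of the vorticity is $\curl\eta$, so that of $u$ is $v$. The first variation of $\tilde u$ in $\Omega$ is therefore $v+\xi\cdot\nabla\bar u$, which is \eqref{DU}.
\end{proof}

\subsection{An energy estimate}

We use arc length along $\Gamma$ and polar coordinates $(\rho,\varphi)$ in its normal planes, with a periodic frame of twist $O(\eps)$. In these coordinates the Euclidean metric is that of a straight periodic cylinder, up to a relative error $O(\eps\rho)$. Around a straight cylinder, a harmonic gradient of finite energy carries no flux of angular momentum. The next lemma shows that around $\Gamma$ this flux is small.

\begin{lem}\label{lem-flux}
Let $h$ be harmonic in $\{\frac32<\rho<R_\eps\}$, and let $\|\nabla h\|$ be the $L^2$ norm of its gradient there. For $2\le\rho_0\le3$, the integral
\[
I(\rho_0)=\int_{\rho=\rho_0}\del_\rho h\,\del_\varphi h,
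\]
taken with the area element of the straight cylinder, satisfies $|I(\rho_0)|\le C\eps\ell^{1/2}\|\nabla h\|^2$.
\end{lem}

\begin{proof}
All operators and integrals in this proof are those of the straight cylinder. Thus $\dv((I+\mathsf B)\nabla h)=0$, with $|\mathsf B|\lesssim\eps\rho$. Let $f=\del_\varphi h|_{\rho=\rho_0}$. By interior regularity, $\|f\|_{H^1}\lesssim\|\nabla h\|$. Let $\psi$ be the decaying solution of $\Delta\psi=0$ in $\rho>\rho_0$ with boundary value $f$.

Since $f$ has mean zero in $\varphi$, the maximum principle shows that each Fourier coefficient of $\psi$ decays at least as fast as $\rho_0/\rho$. Hence $\|\psi\|_{L^2(\rho<2R_\eps)}\lesssim\ell^{1/2}\|f\|_{L^2}$. We also have $\|\nabla\psi\|_{L^2}\lesssim\|f\|_{H^1}$. Caccioppoli's inequality on dyadic shells now gives
\begin{equation}\label{psi}
\|\psi\|_{L^2(\rho<R_\eps)}+\|\rho\nabla\psi\|_{L^2(\rho<R_\eps)}\lesssim\ell^{1/2}\|\nabla h\| .
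\end{equation}

Let $\chi_1(\rho)$ equal one for $\rho\le R_\eps/2$ and vanish near $R_\eps$, with $|\chi_1'|\lesssim\eps$. Test the equation for $h$ with $\chi_1\psi$, test the equation for $\psi$ with $\chi_1h$, and subtract. The boundary term $\int_{\rho=\rho_0}h\,\del_\rho\psi$ vanishes, because the Dirichlet-to-Neumann map of the straight cylinder is symmetric and commutes with $\del_\varphi$. We obtain
\[
|I(\rho_0)|\le C\eps\|\nabla h\|^2+\Big|\int\mathsf B\nabla h\cdot\nabla(\chi_1\psi)\Big|+\Big|\int\nabla\chi_1\cdot(\psi\nabla h-h\nabla\psi)\Big|,
\]
with integrals over $\rho>\rho_0$. In the term $h\nabla\psi$ we may subtract from $h$ its mean in $\varphi$, since $\psi$ has mean zero. On each circle, the difference is bounded in $L^2$ by $\rho|\nabla h|$. Both integrals are therefore at most $C\eps\|\nabla h\|$ times the left-hand side of \eqref{psi}.
\end{proof}

\begin{prop}\label{prop-energy}
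Let $\del_ta=\cT a+f$, with $a$ and $f$ continuous in time with values in $L^2(M_\eps)$. Let $v$ be given by \eqref{defT} and put $E=\|v\|_{L^2(\R^3)}^2$. Then
\begin{equation}\label{energy}
|E'|\le C\eps\ell\,E+CE^{1/2}\|f\|_{L^2}.
\end{equation}
Consequently there is $K_0$ such that, for $t\le\tau_0/\eps$,
\begin{equation}\label{L2}
\|a(t)\|_{L^2}\le\eps^{-K_0}\Big(\|a(0)\|_{L^2}+\sup_{[0,t]}\|f\|_{L^2}\Big).
\end{equation}
\end{prop}

\begin{proof}
Fix a time $t_1$. We first extend the velocity of $\bar Y$ to all of $\R^3$ in a convenient way. Let $\chi(\rho)$ equal one for $\rho\le2$ and vanish for $\rho\ge3$, and let $w_0=\chi(\rho)\del_\varphi$. By \eqref{geometry}, the field $\del_t\bar Y\circ\bar Y^{-1}-w_0$ is $O(\eps\ell)$ in $C^1(\Omega)$. Let $w_1$ be its extension, and put $w=w_0+w_1$.

For $t$ near $t_1$, choose diffeomorphisms $\Phi_t$ of $\R^3$ with $\Phi_t\circ\bar Y(t_1)=\bar Y(t)$, such that $\Phi_{t_1}=\mathrm{id}$ and $\del_t\Phi_{t_1}=w$. We have $E=\min_h\|\eta-\nabla h\|_{L^2}^2$. Pulling back by $\Phi_t$,
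\[
E(t)=\min_h\int\mathsf A_t(\eta_t-\nabla h)\cdot(\eta_t-\nabla h).
\]
Here $\mathsf A_t$ is built from $\Phi_t$ as in \eqref{fixedpoint}, and $\eta_t$ corresponds to $-\iota_{a(t)}\beta$ under the fixed map $\bar Y(t_1)$. At $t=t_1$ we therefore have
\[
\del_t\mathsf A_t=(\dv w)I-\nabla w-\nabla w^T,\qquad\del_t\eta_t=(v+\tilde f)\times\bar\omega,
\]
where $\tilde f\circ\bar Y=\nabla\bar Yf$. The derivative of the minimum is obtained by differentiating at the minimiser, so
\[
E'=2\int_\Omega v\cdot\big((v+\tilde f)\times\bar\omega\big)+\int_{\R^3}\big(|v|^2\dv w-2v\cdot(v\cdot\nabla)w\big).
\]

In the first integral $v\cdot(v\times\bar\omega)=0$, which leaves $O(E^{1/2}\|f\|_{L^2})$. In the second, $w_1$ contributes $O(\eps\ell E)$. Up to $O(\eps)$, the field $w_0$ is divergence free, and its only strain is the shear $\rho\chi'(\rho)$ between the radial and azimuthal directions. This shear is supported outside $\Omega$, where $v=-\nabla h$ with $h$ harmonic. So $w_0$ contributes
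\[
-2\int_2^3\chi'(\rho)I(\rho)\dd\rho+O(\eps E),
\]
which is $O(\eps\ell^{1/2}E)$ by Lemma \ref{lem-flux}. This proves \eqref{energy}.

On the interval $[0,\tau_0/\eps]$, the factor in Gronwall's inequality is $e^{C\tau_0\ell}=\eps^{-C\tau_0}$. Since $\|\cT a\|_{L^2}\lesssim E^{1/2}\lesssim\|a\|_{L^2}$, integrating $\del_ta=\cT a+f$ gives \eqref{L2}.
\end{proof}

\subsection{Higher derivatives}

The equations for the derivatives of $a$ are coupled with coefficients of size one. The coupling is triangular, however, so it costs only powers of $t$.

\begin{thm}[Linear stability]\label{thm-linear}
There is $K$, depending only on $\gamma$, $\tau_0$ and $m$, with the following property. If $\del_ta=\cT a+f$, with $a$ and $f$ continuous in time with values in $H^m(M_\eps)$, then for $t\le\tau_0/\eps$
\[
\|a(t)\|_{H^m}\le\eps^{-K}\Big(\|a(0)\|_{H^m}+\sup_{[0,t]}\|f\|_{H^m}\Big).
\]
\end{thm}

\begin{proof}
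Call a quantity \emph{controlled} if it satisfies such a bound for some $K$. The time integral of a controlled quantity is controlled. Put $\tilde v=\cT a$. For $\alpha\in\mathbb N^2$, let $\cL^\alpha$ be the iterated Lie derivative along the commuting fields $\del_z$ and $\del_\theta$.

\emph{Tangential derivatives.} The maps $\mathcal R_\lambda(z,y)=(z+\lambda_1,e^{i\lambda_2}y)$ preserve $M_\eps$ and $\beta$. Therefore
\begin{equation}\label{equivariance}
\mathcal R_\lambda^*(\cT[\bar Y]a)=\cT[\bar Y\circ\mathcal R_\lambda]\,\mathcal R_\lambda^*a .
\end{equation}
Write $\bar Y\circ\mathcal R_\lambda=\Phi_\lambda\circ\bar Y$, using $\Ext$ as in Lemma \ref{lem-analytic}. The $\lambda$-derivatives of $\nabla\Phi_\lambda$ at $\lambda=0$ are uniformly bounded in $L^\infty$. For any $\Phi$, the field $\cT[\Phi\circ\bar Y]a$ is the pull-back by $\bar Y$ of
\[
\nabla\Phi^{-1}\nabla\Phi^{-T}(\eta-\nabla h),\qquad\text{where }\dv\big(\mathsf A(\eta-\nabla h)\big)=0 .
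\]
By a Neumann series, this operator on $L^2$ depends analytically on $\nabla\Phi\in L^\infty$ near $I$, with uniform bounds. Differentiating \eqref{equivariance} at $\lambda=0$ thus gives
\[
\|\cL^\alpha\cT a-\cT\cL^\alpha a\|_{L^2}\lesssim\sum_{|\alpha'|<|\alpha|}\|\cL^{\alpha'}a\|_{L^2}.
\]
We apply \eqref{L2} to $\cL^\alpha a$ and induct on $|\alpha|$. This shows that $\cL^\alpha a$ and $\cL^\alpha\tilde v$ are controlled in $L^2$ for $|\alpha|\le m$.

\emph{Normal derivatives.} Let $J=\det\nabla\bar Y$, and let $\flat$ lower indices with the metric pulled back by $\bar Y$. In $\Omega$ we have $\dv v=0$ and $\curl v=\curl\eta$. On $M_\eps$ these become
\begin{equation}\label{divcurl}
\dv\tilde v=-\tilde v\cdot\nabla\log J,\qquad\mathrm d\tilde v^\flat=-\mathrm d\iota_a\beta,
\end{equation}
where $\dv$ is the divergence in the coordinates $(z,y)$. The components of $\mathrm d\iota_a\beta$ are linear combinations of $\dv a$ and the components of $\del_za$.

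For $1\le j\le m$, every field $b\in H^j(M_\eps)$ satisfies
\begin{equation}\label{elliptic}
\|b\|_{H^j}\lesssim\|\mathrm db^\flat\|_{H^{j-1}}+\|\dv b\|_{H^{j-1}}+\sum_{|\alpha|\le j}\|\cL^\alpha b\|_{L^2}.
\end{equation}
For $r\le\frac12$ this is interior elliptic regularity. For $r\ge\frac12$ it follows by repeatedly expressing $\del_rb$ through $\dv b$, $\mathrm db^\flat$, tangential derivatives of $b$, and $b$ itself.

Suppose that $\cL^\alpha a$ and $\cL^\alpha\tilde v$ are controlled in $H^{j-1}$ for $|\alpha|\le m-j+1$. We have proved this for $j=1$. Let $|\alpha|\le m-j$. Since
\[
\del_t\dv a=-\tilde v\cdot\nabla\log J+\dv f,
\]
the function $\cL^\alpha\dv a$ is controlled in $H^{j-1}$. So is $\cL^\alpha\del_za$, by hypothesis. By \eqref{divcurl}, both $\cL^\alpha\mathrm d\tilde v^\flat$ and $\dv\cL^\alpha\tilde v$ are then controlled in $H^{j-1}$.

Now apply \eqref{elliptic} to $b=\cL^\alpha\tilde v$, in order of increasing $|\alpha|$. Commuting $\cL^\alpha$ with $\flat$ produces only terms bounded by $\|\cL^{\alpha'}\tilde v\|_{H^j}$ with $|\alpha'|<|\alpha|$. Hence $\cL^\alpha\tilde v$ is controlled in $H^j$, and so is $\cL^\alpha a$ after integration in time. The case $j=m$ is the theorem.
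\end{proof}

\section{The spine of a thin vortex tube}\label{sec-spine}

We return to the original variables and prove first that the tube exists. Recall that $\zeta_0$ and $\vartheta_0$ solve \eqref{slow} with zero initial data, and that they do not depend on $\eps$.

\begin{thm}[Existence and stability]\label{thm-existence}
Let $\gamma$ be a smooth embedded closed curve of length one, let $\tau_0>0$, and let $m\ge3$ be an integer. There are constants $C,n,\eps_0>0$ and smooth vortex tubes
\[
X_0^\eps(s,y)=\gamma(s)+\eps(y_1N_1+y_2N_2)+O(\eps^2\ell)
\]
such that the following holds for $0<\eps<\eps_0$. If $\|X_0-X_0^\eps\|_{H^m(M)}\le\eps^n$, then \eqref{tube} has a solution $X\in C^1([0,\tau_0\eps];H^m(M))$, consisting of vortex tubes, with $X(0)=X_0$. The field $u[X]$ is a finite energy solution of the Euler equations, Lipschitz in space. Uniformly for $0\le t\le\tau_0\eps$,
\begin{align}
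X&=\gamma+tV_\perp+\eps\big(\zeta_0T+e^{i(t/\eps^2+\vartheta_0)}y\big)+O(\eps^2\ell^C)&&\text{in }H^m(M),\label{shape}\\
\omega\circ X&=2\eps^{-2}\big(T+O(\eps\ell)\big)&&\text{in }L^\infty(M),\label{vorticity}
\end{align}
where $\zeta_0$ and $\vartheta_0$ are evaluated at $(s,|y|^2,t/\eps)$.
\end{thm}

By \eqref{shape}, the distance from $X(s,y,t)$ to the curve $\gamma+tV_\perp$ is $\eps|y|+O(\eps^2\ell^C)$. The velocity is Lipschitz, so by the usual energy estimate it is the only Lipschitz solution of finite energy with these initial data.

\begin{proof}
Let $K$ be as in Theorem \ref{thm-linear}. It does not depend on $N$, so we may fix $N>2K+2m+10$ and $n=N+1$. Let $\bar X$ be the tube \eqref{ansatz} given by Proposition \ref{prop-approx}, and put $X_0^\eps=\bar X(0)$. This has the stated form because $p(0)=0$.

Pass to the variables \eqref{scaling}. By Lemma \ref{lem-analytic}, equation \eqref{tube} is an ODE in $H^m(M_\eps)$. Its solution $Y$ exists for as long as it stays within $c_1/2$ of $\bar Y$. Write $Y=\bar Y+\nabla\bar Y\,a$, so that $\|a(0)\|_{H^m}\lesssim\eps^{N-1/2}$. We have
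\[
\del_tY=U[\bar Y]+\mathsf r+a\cdot\nabla\big(U[\bar Y]+\mathsf r\big)+\nabla\bar Y\,\del_ta .
\]
Comparing with \eqref{DU}, the terms $a\cdot\nabla(U[\bar Y])$ cancel. This leaves
\[
\del_ta=\cT a+f,\qquad f=(\nabla\bar Y)^{-1}\big(\mathcal N-\mathsf r-a\cdot\nabla\mathsf r\big),
\]
where $\mathcal N=U[Y]-U[\bar Y]-DU[\bar Y](Y-\bar Y)$. By Lemma \ref{lem-analytic},
\[
\|f\|_{H^m}\lesssim\eps^{-1}\|a\|_{H^m}^2+\eps^{N-1/2}.
\]
As long as $\|a\|_{H^m}\le\eps^{N/2}$, Theorem \ref{thm-linear} gives $\|a\|_{H^m}\lesssim\eps^{N-1-K}$. This is less than $\frac12\eps^{N/2}$ for small $\eps$. By continuity, the solution exists and satisfies $\|a\|_{H^m}\le\eps^{N/2}$ on all of $[0,\tau_0/\eps]$.

Undoing the scaling, and using Lemma \ref{lem-analytic} for the time derivative, we get
\begin{equation}\label{close}
\|X-\bar X\|_{H^m(M)}+\|\del_t(X-\bar X)\|_{H^m(M)}\lesssim\eps^{N/2-m-3/2}\le\eps^3 .
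\end{equation}
Now \eqref{shape} follows from $Z=Z^0(p_0)+\cO(\eps)$. Formula \eqref{vorticity} follows from $\del_s\bar X=T+O(\eps\ell)$ and $\cJ(Z)=1+\cO(\eps^2)$. The statements about $u[X]$ follow from Proposition \ref{prop-evolution} and Lemma \ref{lem-analytic}.
\end{proof}

\subsection{Evolution of a spine}

A vortex line at distance comparable to $\eps$ from the axis moves with speed of order $1/\eps$, which hides the motion of the tube. As for almost-sharp fronts \cite{FLR,KR}, we remove the leading term by taking a first moment across the core.

\begin{defn}
The spine of a vortex tube $X$ is the mean of its vortex lines,
\[
S(s,t)=\frac1\pi\int_\Disc X(s,y,t)\dd y .
\]
\end{defn}

\begin{thm}[Local induction law]\label{thm-spine}
For the solutions of Theorem \ref{thm-existence}, uniformly in $s\in\Torus$ and $0\le t\le\tau_0\eps$,
\[
(\del_tS)_\perp=\Big(\frac12\int_{|s_*-s|>\frac12e^{1/4}\eps}\frac{T_*\times(\gamma-\gamma_*)}{|\gamma-\gamma_*|^3}\dd s_*\Big)_{\!\perp}+O(\eps\ell^C).
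\]
In particular, $\del_tS=\frac12\ell\,\gamma'\times\gamma''+O(1)$.
\end{thm}

\begin{proof}
We have $\del_t\bar X=\del_\tau Z+\eps^{-1}\del_\theta Z$, and the second term has mean zero on $\Disc$. Also
\[
\del_\tau Z=V_\perp+\del_\tau\zeta_0\,T+i\,\del_\tau\vartheta_0\,e^{i\vartheta_0}y+\cO(\eps),
\]
where the third term has mean zero. By \eqref{close},
\[
\del_tS=V_\perp+T\int_0^1\del_\tau\zeta_0\dd q+O(\eps\ell^C).
\]
Finally, $V$ equals the cut-off integral up to $O(\eps)$.
\end{proof}

For a circle of radius $R$, the speed in Theorem \ref{thm-spine} is $\frac1{2R}\big(\log\frac{8R}\eps-\frac14\big)$, which is Kelvin's formula.

\begin{rem}\label{rem-limits}
The following heuristic observations are not used above. They indicate why much longer times need further ideas.

First, Fukumoto and Hattori \cite{FH} found by perturbation theory that a thin ring with this core has a short-wave instability, with growth rate of order $1/\eps$ in our units. So one should not expect stability under perturbations of size $\eps^n$ beyond times of order $\eps\ell$.

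Second, the relative change of $\langle|\omega|\rangle$ is $\eps(\del_s\zeta_0-k\cdot c_0)$ to leading order. At the edge $q=1$ of the core, \eqref{slow} shows that this equals $t\,T\cdot\del_sG$. So unless $T\cdot\del_sG$ vanishes, the vorticity at the edge departs steadily from its initial value, whereas our energy estimate needs a nearly uniform core.
\end{rem}

\appendix
\section{Asymptotics for the Biot--Savart integral}

The first lemma is a version of the parameterised integral of \cite{FR12,KR} that is valid to all orders. Its leading terms are classical \cite{CT}. For a smooth embedded closed curve $\Gamma$, put
\[
b_\Gamma(x)=\frac12\oint\frac{\mathrm d\Gamma\times(x-\Gamma)}{|x-\Gamma|^3}.
\]
For $x$ near $\Gamma$, let $d$ be the vector to $x$ from the nearest point of $\Gamma$. Let $\mathsf t$ and $\mathsf k$ be the unit tangent and the curvature vector at that point.

\begin{lem}\label{lem-filament}
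There are smooth vector fields $A$ and $B$ near $\Gamma$, depending smoothly on any parameters in $\Gamma$, such that
\begin{equation}\label{filament}
b_\Gamma=\frac{A\times d}{|d|^2}-\log|d|\,\curl A+\curl B,\qquad A=\big(1+\tfrac12\mathsf k\cdot d\big)\mathsf t+O(|d|^2).
\end{equation}
On $\Gamma$ we have $\curl A=\frac12\mathsf t\times\mathsf k$, and $\curl B$ is the finite part $G$ defined for $\Gamma$ as in \eqref{defG}.
\end{lem}

\begin{proof}
The field $b_\Gamma$ is the curl of $\frac12\oint\mathrm d\Gamma/|x-\Gamma|$. By the Morse lemma, near the nearest point there is a coordinate $\nu$ on $\Gamma$, smooth in $x$, with $|x-\Gamma|^2=|d|^2+\nu^2$. Up to a smooth term, the potential is therefore $\Psi(|d|^2,x)$, where
\[
\Psi(\varrho,x)=\frac12\int_{-1}^1\frac{f(x,\nu)}{(\varrho+\nu^2)^{1/2}}\dd\nu,\qquad f(x,0)=(1-\mathsf k\cdot d)^{-1/2}\,\mathsf t,
\]
and $f$ is smooth.

Expand $f$ in powers of $\nu$. Odd powers integrate to zero. The integral of $\nu^{2j}(\varrho+\nu^2)^{-1/2}$ is $-\lambda_j\varrho^j\log\varrho$ plus a function analytic at $\varrho=0$, where the $\lambda_j$ are constants and $\lambda_0=1$. A Taylor remainder of order $2j$ contributes a function that is $C^{j-1}$ in $\varrho\ge0$ and smooth in $x$. By Borel's lemma there is thus a smooth $\tilde A(\varrho,x)$, with $\tilde A(0,x)=f(x,0)$, such that $\Psi+\frac12\tilde A\log\varrho$ is smooth up to $\varrho=0$. Parameters can be carried along with $x$.

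Setting $\varrho=|d|^2$, the potential has the form $-A\log|d|+B$. Its curl is \eqref{filament}. On $\Gamma$, we get $\curl A=\mathsf t\times\mathsf k+\frac12\mathsf k\times\mathsf t$.

To identify $\curl B$, now let $\nu$ be arc length from the nearest point. Then
\begin{align*}
\Gamma'\times(x-\Gamma)&=\mathsf t\times d+\nu\,\mathsf k\times d+\tfrac12\nu^2\,\mathsf t\times\mathsf k+O(\nu^2|d|+|\nu|^3),\\
|x-\Gamma|^2&=|d|^2+(1-\mathsf k\cdot d)\nu^2+O(|\nu|^3|d|+\nu^4).
\end{align*}
As $d\to0$, the arc $|\nu|<\rho$ therefore contributes to $b_\Gamma$ the amount
\[
\big(1+\tfrac12\mathsf k\cdot d\big)\frac{\mathsf t\times d}{|d|^2}+\frac12\Big(\log\frac{2\rho}{|d|}-1\Big)\mathsf t\times\mathsf k+O(\rho)+o(1).
\]
Compare this with \eqref{filament}, and let first $d\to0$ and then $\rho\to0$.
\end{proof}

\begin{lem}\label{lem-cauchy}
Let $\Theta_\lambda:\Disc\to\mathbb C$ be a smooth family of embeddings, and let $g_\lambda$ be a smooth family of functions on $\Disc$. If $\mathsf K(w)$ is $\log|w|$, $1/w$ or $1/\bar w$, then
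\[
(\lambda,y)\mapsto\int_\Disc g_\lambda(y_*)\,\mathsf K\big(\Theta_\lambda(y)-\Theta_\lambda(y_*)\big)\dd y_*
\]
is smooth up to $\del\Disc$.
\end{lem}

\begin{proof}
The last two kernels are derivatives of the first. So it suffices to bound all derivatives in $(\lambda,w)$ of the logarithmic potential of a smooth density on $\Theta_\lambda(\Disc)$, for $w$ in the interior. Write the density as the Laplacian of a smooth function on the plane. Green's formula reduces the potential to a smooth term and two layer potentials. The first derivatives of these are combinations of Cauchy integrals
\[
\int_0^{2\pi}\frac{g(\lambda,\theta)}{\Theta_\lambda(e^{i\theta})-w}\dd\theta
\]
and their conjugates, with $g$ smooth. Such integrals are bounded. After an integration by parts in $\theta$, each of their derivatives in $w$ or $\lambda$ is again of this form.
\end{proof}

\begin{cor}\label{cor-slender}
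Let the embedded curve $\Gamma:\Torus\to\R^3$ and the smooth map $Z:M\to\R^3$ depend smoothly on parameters in a compact set. Suppose that, for each $s$, the component of $Z(s,\cdot)$ normal to $\Gamma$ is an embedding of $\Disc$. Then for small $\eps$,
\[
\eps U[\Gamma+\eps Z]=\mathcal A+\eps\log(1/\eps)\,\mathcal B,
\]
where $\mathcal A$ and $\mathcal B$ are smooth in $(s,y)$, in the parameters, and in $\eps$ up to $\eps=0$.

For $\Gamma=\gamma$, put $\Delta=Z(s,y)-Z(s,y_*)$ and $\mathsf e=(\del_sZ(s,y_*))_\perp$. The first two terms of the expansion are
\[
U_0[Z]=\frac i\pi\int_\Disc\frac{\mathrm dy_*}{\overline{\Delta_\perp}}
\]
and
\begin{equation}\label{U1}
\begin{aligned}
U_1[Z]=G+\frac1\pi\int_\Disc\bigg\{&\frac{ik}2\big(\ell-\log|\Delta_\perp|\big)+\frac{k\cdot\Delta_\perp}2\,\frac{i\Delta_\perp}{|\Delta_\perp|^2}\\
&+i\,\frac{\overline{\Delta_\parallel\mathsf e+\frac12\Delta_\parallel^2k}}{\overline{\Delta_\perp}^{\,2}}+\frac{(\mathsf e+\Delta_\parallel k)\times\Delta_\perp}{|\Delta_\perp|^2}\bigg\}\dd y_* .
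\end{aligned}
\end{equation}
\end{cor}

\begin{proof}
With $X=\Gamma+\eps Z$, we have
\[
\eps U[X](s,y)=\frac\eps\pi\int_\Disc b_{X(\cdot,y_*)}\big(X(s,y)\big)\dd y_* .
\]
Apply Lemma \ref{lem-filament} to each vortex line $X(\cdot,y_*)$. The vector $d$ vanishes at $\eps=0$, so $d=\eps\mathsf d$ with $\mathsf d$ smooth in all variables. In a smooth orthonormal frame of the normal plane at the nearest point, $\mathsf d$ is a complex number.

As a function of $y_*$, this number vanishes at $y_*=y$. At $\eps=0$ it equals $\Delta_\perp$, so it is an embedding of $\Disc$ for small $\eps$. By \eqref{filament}, $\eps b$ is a combination with smooth coefficients of
\[
1/\mathsf d,\qquad1/\bar{\mathsf d},\qquad\eps\log|\mathsf d|,\qquad\eps,\qquad\eps\log(1/\eps).
\]
The first claim follows from Lemma \ref{lem-cauchy} with $\Theta_\lambda=-\mathsf d$, where $\lambda$ includes $(s,y,\eps)$.

For $\Gamma=\gamma$, the nearest point has parameter $s+\eps\Delta_\parallel+O(\eps^2)$. Taylor expansion gives $\mathsf d_\parallel=O(\eps)$ and
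\[
\mathsf t=T+\eps(\mathsf e+\Delta_\parallel k)+O(\eps^2),\qquad\mathsf d_\perp=\Delta_\perp-\eps\big(\Delta_\parallel\mathsf e+\tfrac12\Delta_\parallel^2k\big)+O(\eps^2).
\]
The errors in $\mathsf d$ carry a factor $|y-y_*|$, because $\mathsf d$ vanishes at $y_*=y$. We may therefore expand under the integral. Substituting in \eqref{filament}, and using $T\times\mathsf d_\perp/|\mathsf d_\perp|^2=i/\overline{\mathsf d_\perp}$, we obtain $U_0$ and \eqref{U1}.
\end{proof}

\end{document}
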